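\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Convex ancient solutions via a Liouville theorem]{Uniqueness of convex ancient solutions to mean curvature flow via a Liouville theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof of the theorem of Brendle and Choi that a noncompact, strictly convex, uniformly two-convex, noncollapsed ancient mean curvature flow is the bowl soliton. The main step is a Liouville theorem: on a convex, noncollapsed ancient solution, every bounded nonnegative solution of the linearized equation is a multiple of the mean curvature. It follows from an explicit barrier and the classical parabolic Harnack inequality.
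\end{abstract}

\maketitle

\section{Introduction}

Let $n \geq 2$, and let $M_t = \partial \Omega_t$, $t \in (-\infty,0]$, be a smooth mean curvature flow in $\mathbb{R}^{n+1}$, where each $\Omega_t$ is a closed convex domain. We write $\nu$ for the outward unit normal, $A$ for the second fundamental form, $\lambda_1 \leq \hdots \leq \lambda_n$ for the principal curvatures, and $H$ for their sum. The flow is strictly convex if $\lambda_1>0$, and uniformly two-convex if $\lambda_1+\lambda_2 \geq \beta H$ for some $\beta>0$. It is noncollapsed \cite{Sheng-Wang} if $H>0$ and there is an $\alpha>0$ such that every point $x \in M_t$ lies on the boundary of a ball of radius $\alpha/H(x,t)$ contained in $\Omega_t$. The purpose of this paper is to give a short proof of the following result:

\begin{theorem}[Brendle--Choi \cite{BC1},\cite{BC2}]
\label{main.thm}
Assume that the ancient solution $M_t$ is noncompact, strictly convex, uniformly two-convex, and noncollapsed. Then, after a rigid motion, $M_t = M_0 + ct \, e_{n+1}$ for some $c>0$, and $M_0$ is invariant under the rotations about the $x_{n+1}$-axis.
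\end{theorem}

The new ingredient is a statement about the linearized flow:

\begin{theorem}
\label{liouville}
Let $M_t$ be a convex, noncollapsed ancient solution. If $w$ is a bounded nonnegative solution of
\begin{equation}
\label{jacobi}
\frac{\partial}{\partial t} w = \Delta w + |A|^2 w
\end{equation}
on $M_t$, $t \in (-\infty,0]$, then $w$ is a constant multiple of $H$.
\end{theorem}

If $\Omega_0$ contains a ray with direction $e$, this applies to $w=-\langle e,\nu \rangle$, and the conclusion is the equation of a translating soliton. Two-convexity plays no role in this step:

\begin{corollary}
\label{translator}
Every noncompact, strictly convex, noncollapsed ancient solution is a translating soliton.
\end{corollary}

Several proofs of Theorem \ref{main.thm} are known. Brendle and Choi \cite{BC2} find the rate at which the rescaled flow approaches a cylinder as $t \to -\infty$, using the Merle--Zaag lemma \cite{Merle-Zaag} and the shrinker barriers of \cite{ADS}. They then obtain rotational symmetry from a neck improvement theorem, and finally classify the symmetric solutions. Choi, Haslhofer, Hershkovits, and White \cite{CHH},\cite{CHHW} remove the convexity assumption by means of a fine expansion on the neck and the moving plane method. Bamler and Lai \cite{BL1}, and later Choi and Haslhofer \cite{CH3}, show that the solution agrees with a bowl soliton to high order, and conclude by a comparison argument. The closest proof to ours is that of Choi and Haslhofer \cite{CH2}. They deduce that the solution translates from the fine neck theorem of \cite{CHH},\cite{CHHW} and the equality case of Hamilton's Harnack inequality \cite{Hamilton}, and then quote Haslhofer's uniqueness theorem for translators \cite{Haslhofer}. Corollary \ref{translator} is also known, as a consequence of the classification results in \cite{CH1} for $n=3$ and in \cite{BL2} for all $n$.

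All of these proofs rest on quantitative asymptotics over the cylinder. The proof below needs no rate of convergence, and it uses neither Hamilton's Harnack inequality nor any description of the solution near its tip. Besides standard linear theory, it relies on two general facts from the work of Haslhofer and Kleiner \cite{HK}: the gradient estimate, and the subsequential convergence of blow-downs to cylinders.

In Section \ref{asymptotics}, we recall these two facts and derive a lower bound for $H$. In Section \ref{liouville.section}, we prove Theorem \ref{liouville} and Corollary \ref{translator}. The quotient $w/H$, which also appears in \cite{BC2} and \cite{Haslhofer}, satisfies a heat equation with a drift of size at most $CH$. The key observation is that $-1/H$ is a supersolution of this equation, with a surplus of at least $H/n$. Adding a multiple of it to the usual function $|x|^2+2nt$ (cf. \cite{Ecker-Huisken}) therefore absorbs the drift, however large the curvature may be. The resulting barrier controls $w/H$ by its values on a nearly cylindrical region at an earlier time, where the Harnack inequality for uniformly parabolic equations is available. The step from a Harnack inequality to a Liouville theorem is classical. The barrier estimate plays the part of a non-concentration estimate in the sense of Simon \cite{Simon}. Blow-downs of solutions of a linear equation were used to detect translators, in the Lagrangian setting, by Lotay, Schulze, and Sz\'ekelyhidi \cite{LSS}.

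In Section \ref{symmetry.section}, we prove rotational symmetry. The argument there is Haslhofer's \cite{Haslhofer}, which was inspired by Brendle's work on steady Ricci solitons \cite{Brendle}. We give it in full, with some small shortcuts, so that no classification result has to be quoted.

\section{Behavior of the solution as $t \to -\infty$}

\label{asymptotics}

In this section and the next, $M_t$ is a convex, noncollapsed ancient solution, and the origin is a point of $M_0$. Since $H>0$, we have $\Omega_t \subset \Omega_s$ for $s \leq t$. We denote by $\mathcal{M} = \{(x,t): x \in M_t, \, t \leq 0\}$ the space-time track, which is a closed subset of $\mathbb{R}^{n+1} \times \mathbb{R}$. Time derivatives are taken along the normal motion. For $r>0$, we put
\[M_t^r := r^{-1} M_{r^2t}, \qquad \Omega_t^r := r^{-1} \Omega_{r^2t}.\]

\begin{proposition}[Haslhofer--Kleiner \cite{HK}]
\label{background}
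The following statements hold:
\begin{itemize}
\item[(i)] There is a constant $C_0 = C_0(n,\alpha)$ such that $|\nabla H| \leq C_0 H^2$ on $\mathcal{M}$.
\item[(ii)] Every sequence $r_j \to \infty$ has a subsequence along which the flows $M_t^{r_j}$ converge, smoothly on compact subsets of $\mathbb{R}^{n+1} \times (-\infty,0)$, to a rotated copy of $S^m(\sqrt{-2mt}) \times \mathbb{R}^{n-m}$, where $1 \leq m \leq n$. The domains $\Omega_t^{r_j}$ converge to the convex domains bounded by the limit.
\end{itemize}
\end{proposition}

Statement (i) is the curvature estimate \cite[Theorem 1.8]{HK} at the scale $H^{-1}$. Statement (ii) is the blow-down part of the structure theorem \cite[Theorem 1.11]{HK} (Theorem 1.14 in the arXiv version); see also \cite[Theorem 1.3]{Wang}. We recall why it holds for every sequence. Each domain $\Omega_t^r$ contains the origin, and comparison with a shrinking sphere gives $\text{\rm dist}(0,M_t^r) \leq \sqrt{-2nt}$. The structure theorem bounds the curvature at a point in terms of its distance from the domain at a later time. So a subsequence converges smoothly for $t<0$. By Huisken's monotonicity formula \cite{Huisken}, the limit is a self-similar shrinker, and it is not a hyperplane because $M_t$ is not flat. By the structure theorem, the remaining possibilities are those in (ii).

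In the next lemma, it is important that $C_1$ does not depend on $L$.

\begin{lemma}
\label{lower.bound}
Let $C_1 := 2\sqrt{n}/\alpha$, and let $L \geq 1$. If $r$ is sufficiently large (depending on $L$), then $H^{-1} \leq C_1 r$ at all points $(x,t) \in \mathcal{M}$ with $|x| \leq 2Lr$ and $t \geq -r^2$.
\end{lemma}

\textbf{Proof.}
Suppose that the inequality fails at such points $(x_j,t_j)$ for a sequence $r_j \to \infty$. By noncollapsing, $x_j$ lies on the boundary of a ball of radius $2\sqrt{n} \, r_j$ contained in $\Omega_{t_j} \subset \Omega_{-r_j^2}$. Thus $\Omega_{-1}^{r_j}$ contains a ball of radius $2\sqrt{n}$ within distance $2L$ of the origin. By Proposition \ref{background}(ii), a subsequence of these domains converges to a solid cylinder or a ball of radius at most $\sqrt{2n}$. Such a set contains no ball of radius $2\sqrt{n}$. \qed

\section{The Liouville theorem}

\label{liouville.section}

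For a function $v$ on $\mathcal{M}$, we define
\[\mathcal{L} v := \frac{\partial}{\partial t} v - \Delta v - 2 \, \langle \nabla \log H,\nabla v \rangle.\]
The equation $\mathcal{L} v = 0$ is invariant under parabolic rescaling. Since $H$ solves (\ref{jacobi}), the product rule gives
\begin{equation}
\label{quotient}
\mathcal{L} \Big ( \frac{w}{H} \Big ) = \frac{1}{H} \, \Big ( \frac{\partial}{\partial t} w - \Delta w - |A|^2 w \Big )
\end{equation}
for every function $w$. Taking $w=-1$, we obtain
\begin{equation}
\label{surplus}
\mathcal{L}(-H^{-1}) = \frac{|A|^2}{H} \geq \frac{H}{n}.
\end{equation}
Moreover, for each $x_0 \in \mathbb{R}^{n+1}$, the function $|x-x_0|^2+2nt$ solves the heat equation on $M_t$. Hence, by Proposition \ref{background}(i),
\begin{equation}
\label{deficit}
\mathcal{L}(|x-x_0|^2+2nt) = -4 \, \langle \nabla \log H,x-x_0 \rangle \geq -4C_0 H \, |x-x_0|.
\end{equation}

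We now fix $L$ so large that
\begin{equation}
\label{choice.of.L}
\frac{2n}{L^2} + \frac{4nC_0C_1}{L} \leq \frac{1}{8},
\end{equation}
and we consider the compact sets
\begin{align*}
Q_r &:= \{(x,t) \in \mathcal{M}: |x| \leq Lr, \, t \geq -r^2\}, \\
D_r &:= \{(x,t) \in \mathcal{M}: |x| \leq 2Lr, \, t = -r^2\}.
\end{align*}
The sets $Q_r$ increase with $r$ and exhaust $\mathcal{M}$. The set $D_r$ is nonempty, since $L \geq \sqrt{2n}$, and it is contained in $Q_{2r}$.

\begin{lemma}
\label{barrier}
If $r$ is sufficiently large, then every solution of $\mathcal{L} v = 0$ satisfies
\[\sup_{Q_r} v \leq \frac{7}{8} \, \sup_{D_r} v + \frac{1}{8} \, \sup_{Q_{2r}} v.\]
\end{lemma}

\textbf{Proof.}
Fix a point $(x_0,t_0) \in Q_r$. On the compact set
\[U := \{(x,t) \in \mathcal{M}: |x-x_0| \leq Lr, \, -r^2 \leq t \leq t_0\} \subset Q_{2r},\]
we define
\[\Phi := \frac{|x-x_0|^2+2n(t+r^2)}{L^2r^2} + \frac{4nC_0}{Lr} \, \Big ( C_1 r - \frac{1}{H} \Big ).\]
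By (\ref{surplus}) and (\ref{deficit}),
\[\mathcal{L} \Phi \geq -\frac{4C_0H}{Lr} + \frac{4nC_0}{Lr} \cdot \frac{H}{n} = 0\]
on $U$. By Lemma \ref{lower.bound}, the second term in $\Phi$ is nonnegative on $U$. Therefore $\Phi \geq 0$ on $U$, and $\Phi \geq 1$ where $|x-x_0|=Lr$. Finally, (\ref{choice.of.L}) gives $\Phi(x_0,t_0) \leq \frac{1}{8}$.

Let $a := \sup_{D_r} v$ and $b := \sup_{Q_{2r}} v$, so that $a \leq b$. The inequality $v \leq a+(b-a)\Phi$ holds at the points of $U$ where $t=-r^2$ or $|x-x_0|=Lr$. By the maximum principle, it holds throughout $U$. At the point $(x_0,t_0)$, it gives $v(x_0,t_0) \leq a+\frac{1}{8}(b-a)$. \qed \\

We will use the parabolic Harnack inequality \cite{Moser},\cite{Krylov-Safonov} in the following form. Let $K$ be a compact subset of a connected manifold $\Sigma$, and let $t_1<t_2$ be points of an open interval $I$. Then every nonnegative solution of a parabolic equation $\frac{\partial}{\partial t} v = a^{kl} \partial_k \partial_l v + b^k \partial_k v$ on $\Sigma \times I$ satisfies
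\[\sup_K v(\cdot,t_1) \leq C \inf_K v(\cdot,t_2).\]
The constant depends on the equation only through local bounds for the coefficients and the ellipticity. \\

\textbf{Proof of Theorem \ref{liouville}.}
Let $v := w/H - \inf_{\mathcal{M}} (w/H)$. Then $v \geq 0$, $\inf_{\mathcal{M}} v = 0$, and $\mathcal{L} v = 0$ by (\ref{quotient}). We have to show that $v$ vanishes.

Put $N(r) := \sup_{Q_r} v$. Since $w$ is bounded, Lemma \ref{lower.bound} gives $N(r) = O(r)$. So we cannot have $N(2r) > 4N(r)$ for all large $r$, and there is a sequence $r_j \to \infty$ with $N(2r_j) \leq 4N(r_j)$. Lemma \ref{barrier} then gives $N(r_j) \leq \sup_{D_{r_j}} v + \frac{1}{2} N(r_j)$, that is,
\begin{equation}
\label{step.1}
N(r_j) \leq 2 \sup_{D_{r_j}} v.
\end{equation}

After passing to a subsequence, the flows $M_t^{r_j}$ converge as in Proposition \ref{background}(ii). For $t \in (-2,-\frac{1}{8})$ and $j$ large, we can thus parametrize a part of $M_t^{r_j}$ containing $M_t^{r_j} \cap B_{3L}(0)$ by the connected manifold $S^m \times B_{4L}^{n-m}$. In these coordinates, the functions $v(r_jx,r_j^2t)$ solve parabolic equations whose coefficients converge smoothly to those of the heat equation on the limit flow. The Harnack inequality with $t_1=-1$ and $t_2=-\frac{1}{4}$ yields
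\begin{equation}
\label{step.2}
\sup_{D_{r_j}} v \leq C \inf_{D_{r_j/2}} v,
\end{equation}
where $C$ is independent of $j$.

Finally, we apply Lemma \ref{barrier} to the function $-v$, with $r=r_j/2$. Since $-v \leq 0$, this gives
\begin{equation}
\label{step.3}
\inf_{D_{r_j/2}} v \leq \frac{8}{7} \inf_{Q_{r_j/2}} v.
\end{equation}
The right hand side of (\ref{step.3}) converges to $\frac{8}{7} \inf_{\mathcal{M}} v = 0$. By (\ref{step.1}) and (\ref{step.2}), it follows that $N(r_j) \to 0$. Since $N$ is nondecreasing, $v$ vanishes identically. \qed \\

Recall that $\langle X,\nu \rangle$ solves (\ref{jacobi}) for every Killing vector field $X$ on $\mathbb{R}^{n+1}$, since the isometries generated by $X$ map solutions of the flow to solutions. \\

\textbf{Proof of Corollary \ref{translator}.}
The closed convex set $\Omega_0$ is unbounded, so it contains a ray $\{se: s \geq 0\}$ with $|e|=1$. This ray lies in every $\Omega_t$, and convexity implies $0 \leq -\langle e,\nu \rangle \leq 1$ on $\mathcal{M}$. By Theorem \ref{liouville}, $-\langle e,\nu \rangle$ is a constant multiple of $H$. It does not vanish identically, since $A$ is positive definite. Hence
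\[H = -c \, \langle e,\nu \rangle\]
for some constant $c>0$. This identity says that the constant vector field $(ce,1)$ is tangent to $\mathcal{M}$. As $\mathcal{M}$ is closed, we conclude that $M_t = M_0+ct \, e$ for all $t \leq 0$. \qed

\section{Rotational symmetry of the soliton}

\label{symmetry.section}

From now on, $M_t$ satisfies the assumptions of Theorem \ref{main.thm}. By the proof of Corollary \ref{translator}, we may rotate and rescale so that
\[M_t = M+te, \qquad H = -\langle e,\nu \rangle,\]
where $M := M_0$ and $e := e_{n+1}$ is the direction of a ray in $\Omega_0$. For $h \in \mathbb{R}$, we put
\[M_{\leq h} := M \cap \{x_{n+1} \leq h\}, \qquad \Gamma_h := M \cap \{x_{n+1}=h\}.\]

\begin{lemma}
\label{cylinder}
As $r \to \infty$, the flows $M_t^r$ converge to the shrinking cylinder $\Sigma_t := S^{n-1}(\sqrt{-2(n-1)t}) \times \mathbb{R}$ around the $x_{n+1}$-axis. Moreover, each set $M_{\leq h}$ is compact.
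\end{lemma}

\textbf{Proof.}
Consider any limit in Proposition \ref{background}(ii). Uniform two-convexity gives $m \geq n-1$. Every ray in $\Omega_0$ which starts at the origin lies in all the domains $\Omega_t^r$, and hence in the limit domain. Therefore $m=n-1$, and every such ray lies on the axis of the limit. So the axis is $\mathbb{R} e$, which proves the first statement.

It also follows that every ray in $\Omega_0$ has direction $\pm e$. The direction $-e$ is excluded because $\langle -e,\nu \rangle = H > 0$. Thus the closed convex set $\Omega_0 \cap \{x_{n+1} \leq h\}$ contains no ray, and it is compact. \qed \\

We move the origin to a point of $M$ at which $x_{n+1}$ is minimal, so that $\nu(0)=-e$. This does not affect Lemma \ref{cylinder}. For $\theta>0$, we have
\begin{equation}
\label{slices}
h^{-\frac{1}{2}} \, (\Gamma_{\theta h} - \theta h \, e) = M_{-\theta}^{\sqrt{h}} \cap \{x_{n+1}=0\}.
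\end{equation}
These sets bound convex domains in $\mathbb{R}^n$. Hence, as $h \to \infty$, they converge globally, and not just locally, to the sphere $\Sigma_{-\theta} \cap \{x_{n+1}=0\}$.

Let $u$ be a function on $M$. The function $v(x,t) := u(x-te)$ satisfies $\mathcal{L} v = 0$ if and only if
\begin{equation}
\label{elliptic}
\Delta u + \langle e+2 \, \nabla \log H,\nabla u \rangle = 0.
\end{equation}
For solutions of (\ref{elliptic}) and $h>0$, the maximum principle gives
\begin{equation}
\label{max.principle}
\sup_{M_{\leq h}} |u| = \sup_{\Gamma_h} |u|.
\end{equation}
By (\ref{quotient}), the finite-dimensional space
\[W := \{H^{-1} \langle b,\nu \rangle: b \in \mathbb{R}^{n+1}\}\]
consists of solutions of (\ref{elliptic}). It contains the constants, since $H^{-1} \langle e,\nu \rangle = -1$.

\begin{lemma}[cf. Haslhofer \cite{Haslhofer}]
\label{decay}
There is a constant $\theta = \theta(n) \in (0,\frac{1}{2}]$ with the following property. If $u$ solves {\rm (\ref{elliptic})} on $M$ and
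\[E(h) := \min_{\psi \in W} \, \sup_{M_{\leq h}} |u-\psi|,\]
then $E(\theta h) \leq \frac{\theta}{2} \, E(h)$ for all sufficiently large $h$.
\end{lemma}

\textbf{Proof.}
Let $\theta \in (0,\frac{1}{2}]$, and suppose that $E(\theta h_j) > \frac{\theta}{2} \, E(h_j)$ for a sequence $h_j \to \infty$. We will obtain a contradiction if $\theta$ is small. Since $E$ is nondecreasing, we have $E(h_j)>0$. Choose $\psi_j \in W$ attaining the minimum in the definition of $E(h_j)$, and put $u_j := (u-\psi_j)/E(h_j)$. Then $|u_j| \leq 1$ on $M_{\leq h_j}$.

Let $r_j := \sqrt{h_j}$. The functions
\[v_j(x,t) := u_j(r_jx-h_jt \, e)\]
solve the equation $\mathcal{L} v_j = 0$ on the rescaled flows $M_t^{r_j}$. The last coordinate of the point $r_jx-h_jt \, e$ is $h_j(r_j^{-1} x_{n+1}-t)$. So, on each compact subset of $\mathbb{R}^{n+1} \times (-1,0)$, we have $|v_j| \leq 1$ for $j$ large. By Lemma \ref{cylinder} and interior estimates, a subsequence converges locally smoothly to a solution $v_\infty$ of the heat equation on $\Sigma_t$, $t \in (-1,0)$, with $|v_\infty| \leq 1$. Passing to the limit in the identity
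\[v_j(x+se,t+r_j^{-1}s) = v_j(x,t),\]
we see that $v_\infty$ is independent of $x_{n+1}$.

We may therefore regard $v_\infty$ as a function of $\omega \in S^{n-1}$ and $t$. In the time variable $\tau = -\frac{\log(-t)}{2(n-1)} \in (0,\infty)$, it solves the heat equation on the unit sphere. The first three distinct eigenvalues of $-\Delta_{S^{n-1}}$ are $0$, $n-1$, and $2n$, and the first two eigenspaces span the affine functions. At $t=-\theta$, we have $e^{-2n\tau} = \theta^{\frac{n}{n-1}}$. Expanding in spherical harmonics, we find $a \in \mathbb{R}$ and $b \in \mathbb{R}^n$ such that
\[\sup_{\omega \in S^{n-1}} |v_\infty(\omega,-\theta) - a - \langle b,\omega \rangle| \leq C(n) \, \theta^{\frac{n}{n-1}}.\]

Now let
\[\tilde{\psi}_j := a + \sqrt{\frac{n-1}{2\theta h_j}} \; \frac{\langle b,\nu \rangle}{H} \in W.\]
Under the identification (\ref{slices}), the restriction of $u_j$ to $\Gamma_{\theta h_j}$ converges uniformly to $v_\infty(\omega,-\theta)$. By Lemma \ref{cylinder}, the restriction of $\tilde{\psi}_j$ converges uniformly to $a+\langle b,\omega \rangle$. Using (\ref{max.principle}), we obtain
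\[\frac{\theta}{2} < \frac{E(\theta h_j)}{E(h_j)} \leq \sup_{M_{\leq \theta h_j}} |u_j-\tilde{\psi}_j| = \sup_{\Gamma_{\theta h_j}} |u_j-\tilde{\psi}_j| \leq C(n) \, \theta^{\frac{n}{n-1}} + o(1).\]
This is impossible if $C(n) \, \theta^{\frac{1}{n-1}} < \frac{1}{2}$. \qed \\

\textbf{Proof of Theorem \ref{main.thm}.}
It remains to show that $M$ is rotationally symmetric. Let $J$ be an anti-symmetric matrix with $Je=0$, and let $u := H^{-1} \langle Jx,\nu \rangle$. The Killing vector field $Jx$ is invariant under translation along $e$, so $u$ solves (\ref{elliptic}). By Lemma \ref{cylinder} and (\ref{slices}), both $|Jx|$ and $H^{-1}$ are $O(\sqrt{h})$ on $\Gamma_h$ as $h \to \infty$. In view of (\ref{max.principle}), this gives $E(h) \leq Ch$ for $h$ large. Iterating Lemma \ref{decay}, we obtain
\[E(h) \leq \Big ( \frac{\theta}{2} \Big )^k \, E(\theta^{-k} h) \leq 2^{-k} \, Ch\]
for all large $h$ and all $k \geq 1$. Hence $E(h)=0$.

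So, for each large $h$, there is a vector $b \in \mathbb{R}^{n+1}$ such that $\langle Jx,\nu \rangle = \langle b,\nu \rangle$ on $M_{\leq h}$. Since $\nu(0)=-e$ and $Je=0$, the left hand side vanishes at the origin together with its gradient. It follows that $b$ is tangent to $M$ at the origin, and that $A(b,\cdot)=0$ there. Strict convexity forces $b=0$.

Thus $\langle Jx,\nu \rangle = 0$ on all of $M$, for every $J \in so(n)$. Consequently, $M$ is invariant under the rotations about the $x_{n+1}$-axis. \qed

\end{document}
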